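\documentclass[12pt,oneside]{amsart}
\usepackage{geometry,amsmath,amssymb,mathtools,enumerate}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{problem}{Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\lr}{\leftrightarrow}

\begin{document}

\title[The giant cluster on high-dimensional tori]{Connecting probabilities and the giant cluster for percolation on high-dimensional tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
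We determine the size of the largest cluster of Bernoulli percolation on high-dimensional tori in the whole barely supercritical regime. Let $V$ be the volume of the torus, and let $p_c$ and $\theta$ be the critical point and the percolation probability of $\ZZ^d$. If $p\downarrow p_c$ with $(p-p_c)V^{1/3}\to\infty$, then the largest cluster has $(1+o(1))\theta(p)V$ vertices and every other cluster has $o(\theta(p)V)$ vertices. This holds for the nearest-neighbor model when $d\ge 11$ and for sufficiently spread-out models when $d>6$.

We also show that on every finite transitive graph satisfying the triangle condition, the largest cluster at $p=(1+\eps)p_c$ has order $\eps V$ for all small $\eps\ge V^{-1/3}$. Borgs, Chayes, van der Hofstad, Slade and Spencer (2005) proved the upper bound and left the lower bound open.

The proofs parallel, in Bernoulli percolation, an idea that Cai and Ding (2024) developed for the metric graph Gaussian free field: point-to-set connecting probabilities can be treated as harmonic functions, and this controls the probability of joining two explored clusters.
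\end{abstract}

\maketitle

\section{Introduction}

This paper is about the emergence of the giant cluster just above the critical window of percolation on a finite graph. We begin with the model. Let $G$ be a finite, connected, vertex-transitive simple graph with $V$ vertices and degree $\Delta$, and fix a vertex $o$. Bernoulli percolation on $G$ is constructed for all parameters at once as follows.
\begin{enumerate}
\item Give the edges independent weights $U_e$, uniform on $[0,1]$.
\item Call $e$ \emph{$p$-open} if $U_e\le p$. A \emph{$p$-cluster} is the vertex set of a connected component of the graph of $p$-open edges.
\end{enumerate}
We write $\cC_p(x)$ for the $p$-cluster of $x$, and $\cC_p^{(1)},\cC_p^{(2)},\dots$ for the $p$-clusters in decreasing order of size. The two-point function is $\tau_p(x,y):=\PP(y\in\cC_p(x))$, and the susceptibility is $\chi(p):=\EE|\cC_p(o)|$.

On the complete graph, with $p=(1+\eps)/V$ and $\eps\to0$, the following holds in probability \cite{Bol,Luc}:
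\begin{align}
&\text{when } \eps V^{1/3}\to-\infty, && |\cC_p^{(1)}|\asymp \eps^{-2}\ln(|\eps|^3V);\label{ER1}\\
&\text{when } \eps V^{1/3}=O(1), && |\cC_p^{(1)}|\asymp V^{2/3};\label{ER2}\\
&\text{when } \eps V^{1/3}\to+\infty, && |\cC_p^{(1)}|=(2+o(1))\eps V,\quad |\cC_p^{(2)}|=o(\eps V).\label{ER3}
\end{align}
Here $f\lesssim g$ means $f\le Cg$ for a constant $C$, and $f\asymp g$ means $f\lesssim g\lesssim f$.

Borgs, Chayes, van der Hofstad, Slade and Spencer \cite{B1,B2} set out to extend this picture to all transitive graphs satisfying a triangle condition, with the hypercube and high-dimensional tori as main examples. They proved the analogue of \eqref{ER2}, and the upper bound in \eqref{ER1}. Above the window they proved $\EE|\cC_p^{(1)}|\lesssim\eps V$, without a matching lower bound. The analogue of \eqref{ER3} was later established for two-dimensional Hamming graphs, slightly away from the window, in \cite{HL}. Following partial results in \cite{B3}, van der Hofstad and Nachmias \cite{HN} proved it for the hypercube and for a class of graphs with diverging degree and good random walk mixing. The uniqueness theorem of Easo and Hutchcroft \cite{EH} concerns giant clusters of positive density.

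For tori of fixed dimension, the critical point of $\ZZ^d$ was shown to lie in the window in \cite{HH1,HH2}. The two-point function in the window was determined by Hutchcroft, Michta and Slade \cite{HMS}, and the scaling limit of the cluster sizes in the window by Blanc-Renaudie and Nachmias \cite{BN}. We refer to \cite[Chapter 13]{HHbook} for a survey. On $\ZZ^d$ with $d\ge9$, Gu, Hutchcroft and Li \cite{GHL} recently constructed a renormalization at the correlation length $\eps^{-1/2}$, and found the near-critical order of the diffusivity, the time constant and the slab thresholds. On a torus this length exceeds the side length for part of the barely supercritical regime. To our knowledge, the following has remained open.

\begin{problem}
Does the triangle condition force $|\cC_p^{(1)}|$ to be of order $\eps V$ above the window? On a high-dimensional torus, is there a unique giant cluster of deterministic density for all $V^{-1/3}\ll\eps\ll1$?
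\end{problem}

We answer both questions affirmatively.

\subsection{The giant cluster on the torus}

Fix $d>6$ and $L\ge1$, and join $x,y\in\ZZ^d$ by an edge when $0<\|x-y\|_1\le L$. Let $p_c$, $\theta(p)$ and $\tau_p^{\ZZ}(x)$ be the critical point, the percolation probability and the two-point function of this graph. With $|\cdot|$ the sup-norm, we assume
\begin{equation}\label{A}
\tau^{\ZZ}_{p_c}(x)\asymp g(x):=(1+|x|)^{2-d}.
\end{equation}
This is a theorem for $L=1$ and $d\ge11$ \cite{Hara,FH}, and for every $d>6$ when $L$ is large \cite{HHS}. It implies $\theta(p)\asymp p-p_c$ for $p>p_c$ \cite{BA}. For $r>2L$, let $\TT_r^d$ be the quotient of this graph by $r\ZZ^d$, so that $V=r^d$.

\begin{theorem}\label{thm_torus}
Assume \eqref{A}. There exists $\eps_*>0$ such that for every $\delta>0$ there is $\lambda<\infty$ with the following property. If $0<\eps\le\eps_*$, $\eps^3V\ge\lambda$ and $p=(1+\eps)p_c$, then on $\TT_r^d$,
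\begin{equation}\label{main}
\EE\Big[\big(|\cC_p^{(1)}|-\theta(p)V\big)^2+\sum\nolimits_{i\ge2}|\cC_p^{(i)}|^2\Big]\le\delta\,(\eps V)^2 .
\end{equation}
In particular, as $\eps^3V\to\infty$,
\[
\frac{|\cC_p^{(1)}|}{\theta(p)V}\to1\quad\text{and}\quad\frac{|\cC_p^{(2)}|}{|\cC_p^{(1)}|}\to0\quad\text{in probability},\qquad\text{and}\qquad\frac{\chi(p)}{\theta(p)^2V}\to1 .
\]
\end{theorem}

\begin{remark}[range and scope]
The condition $\eps^3V\to\infty$ cannot be dropped, because the largest cluster is not concentrated inside the window \cite{HH2,BN}. We do not determine the order of $|\cC_p^{(2)}|$.
\end{remark}

\subsection{General transitive graphs}

Let $\Lambda\ge2$. We say that a graph $G$ and a number $p_c\in(0,1)$ satisfy the \emph{mean-field condition} with constant $\Lambda$ if
\begin{equation}\label{MF}
\begin{gathered}
p_c\Delta\le\Lambda,\qquad p_c\le1-\Lambda^{-1},\qquad \chi(p_c)\ge\Lambda^{-1}V^{1/3},\\
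\chi\big((1-\eta)p_c\big)\le\Lambda/\eta\quad\text{for all }\eta\in(0,1].
\end{gathered}
\end{equation}
Throughout, $\eps_*:=1/(2\Lambda)$, and $T$ denotes the matrix $(\tau_{p_c}(x,y))_{x,y}$.

\begin{theorem}\label{thm_general}
Assume \eqref{MF}. For $V^{-1/3}\le\eps\le\eps_*$ and $p=(1+\eps)p_c$,
\[
\EE|\cC_p^{(1)}|\asymp\eps V,\qquad\chi(p)\asymp\eps^2V,
\]
and for every $t\ge1$,
\[
\PP\big(t^{-1}\eps V\le|\cC_p^{(1)}|\le t\,\eps V\big)\ge1-C/t .
\]
All constants depend only on $\Lambda$.
\end{theorem}

\begin{remark}[the triangle condition]
In \cite{B1}, $p_c$ is defined by $\chi(p_c)=\lambda_0V^{1/3}$, and the triangle condition is $T^3(x,y)\le\one_{x=y}+a_0$. This implies \eqref{MF}, with $\Lambda$ depending only on $\lambda_0$ and $a_0$, as soon as $a_0<1$ and $\chi(p_c)\ge2$. Indeed, the Aizenman--Newman inequalities $(1-a_0)\Delta\chi^2\le\chi'\le\Delta\chi^2$ hold on $[0,p_c]$ (see \cite{AN,B1}). Integrating them gives $\frac12\le p_c\Delta\le(1-a_0)^{-1}$ and the last bound in \eqref{MF}. Also $p_c\le T^3(x,y)\le a_0$ for neighbors $x,y$.
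\end{remark}

\begin{remark}[uniqueness needs more than \eqref{MF}]
Join two copies of the complete graph on $n$ vertices by a perfect matching, and take $p_c=1/n$. Then \eqref{MF} holds. When $n^{-1/3}\ll\eps\ll1$, each copy has its own giant cluster. The expected number of open matching edges is bounded, so with high probability none of them touches either giant. Such graphs are among the obstructions identified in \cite{EH}.
\end{remark}

\subsection{The connecting probability between two clusters}

Theorem \ref{thm_torus} rests on the following estimate, which needs no geometry. A \emph{measure} is a non-negative function on the vertices, $|\mu|$ is its total mass, and $T\mu$ is its potential.

\begin{proposition}\label{prop_join}
Suppose that all entries of $T^3$ are at most $\Lambda$. Let $\eps_0,\sigma\in(0,1]$, $p_0=(1+\eps_0)p_c$ and $p=p_0+\sigma p_c<1$. Let $K\ni x$ and $\Gamma\ni z$ be disjoint connected sets. Let $\nu$ and $\mu$ be non-zero measures supported on $K$ and $\Gamma$ respectively, with $T\nu\le1$ and $T\mu\le1$ at every vertex. Put $m:=\langle\nu,T\mu\rangle$. Then, for some $c=c(\Lambda)>0$,
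\[
\PP\big(z\notin\cC_p(x)\mid\cC_{p_0}(x)=K,\ \cC_{p_c}(z)=\Gamma\big)\le2\exp\Big(-c\,\eps_0\min\big\{\sigma m,\ m^2|\nu|^{-3/2}\big\}\Big).
\]
\end{proposition}

\textbf{Conventions on constants.} The values of $C$ and $c$ may change from line to line. These and all implicit constants depend only on $\Lambda$ for general graphs, and only on $d$ and $L$ for the torus. Any further dependence is displayed, as in $C(B)$. Numbered constants do not change.

\subsection{Intuition behind the proofs}

Our argument has a parallel in the work of Cai and Ding \cite{CD} on the metric graph Gaussian free field. They show that the probability of connecting a point to a set behaves like a harmonic function of the point \cite[Propositions 1.5 and 1.6, Lemma 2.17]{CD}. They then join two explored clusters through a formula of Lupu and Werner \cite{LW}, in which the probability of failure is exponential in a product of two harmonic averages \cite[Corollary 2.7]{CD}. Proposition \ref{prop_join} is a Bernoulli counterpart of this step. On the torus, $m\gtrsim V^{-2/3}|\nu||\mu|$ is again bounded below by a product of two one-cluster quantities.

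There is no exact formula for Bernoulli percolation. What survives of harmonicity is that the flux of a connecting probability through \emph{every} surface separating two sets is bounded below by one and the same number. This is a form of the Simon--Lieb inequality \cite{Sim,Lieb}. We apply it to the boundary of a growing supercritical cluster, whose shape we do not know. As in Duminil-Copin and Tassion \cite{DT}, the flux through that boundary bounds a derivative in $p$ from below. This has two consequences.
\begin{enumerate}
\item A critical cluster $\Gamma$ of size $V^{2/3}$ emits a flux that makes it gain order $V$ vertices per unit of $\eps$. This gives Theorem \ref{thm_general}.
\item On the torus, such a cluster has a potential of order one everywhere. It therefore absorbs, after a small sprinkling, nearly every cluster of size much larger than $\eps^{-2}$. This gives Theorem \ref{thm_torus}.
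\end{enumerate}

Several other ideas are borrowed. Sprinkling to merge large clusters goes back to \cite{AKS}. Counting the edges where a set touches a large cluster is central in \cite{HN} and \cite{DERST}. Capacities and boundary fluxes in critical high-dimensional percolation are studied in \cite{ASS,AS,PS}. The entropy comparison in Section \ref{sec_pre} follows \cite{DM,Hut22}. The thin-level argument in Section \ref{sec_lattice} is from \cite{KN}, and the coupling of the torus with $\ZZ^d$ is from \cite{BS,HH1}.

\subsection{Organization of the paper}

Section \ref{sec_pre} contains notation and basic estimates. Theorem \ref{thm_general} is proved in Section \ref{sec_growth}, and Proposition \ref{prop_join} in Section \ref{sec_join}. In Section \ref{sec_absorb} we bound the mean size of the largest cluster on the torus from below. In Section \ref{sec_lattice} we compare the torus with $\ZZ^d$ and prove Theorem \ref{thm_torus}.

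\section{Preliminaries}\label{sec_pre}

\subsection{Basic notations}

\begin{itemize}
\item For a vertex set $S$, $\partial S$ is the set of ordered adjacent pairs $(a,b)$ with $a\in S$ and $b\notin S$. An edge \emph{touches} $S$ if it has an endpoint in $S$. For disjoint $S,S'$, $N(S,S')$ is the number of edges between them.
\item $\cC_p^S(x)$ is the $p$-cluster of $x$ in the graph $G\setminus S$; it is empty if $x\in S$. We put $\tau_p^S(x,y):=\PP(y\in\cC_p^S(x))$ and $\chi_p^S(x):=\EE|\cC_p^S(x)|$.
\item For real $k\ge1$, $\vartheta_p(k):=\PP(|\cC_p(o)|\ge k)$ and $Z_p(k):=\#\{x:|\cC_p(x)|\ge k\}$.
\item $f_p(\ell)$ is the probability that some $p$-open self-avoiding path with $\ell$ edges starts at $o$.
\item $\PP_p$ is the law of the set of $p$-open edges.
\end{itemize}
The matrix $T$ is symmetric and positive semi-definite, since $\langle\phi,T\phi\rangle=\EE\sum_i\big(\sum_{x\in\cC_{p_c}^{(i)}}\phi(x)\big)^2$.

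\subsection{Standard tools}

We use the Harris and BK inequalities freely \cite{Gri}. The latter gives the tree-graph bound
\begin{equation}\label{tree}
\PP\big(y,z\in\cC_p(x)\big)\le\sum\nolimits_w\tau_p(x,w)\tau_p(w,y)\tau_p(w,z),\qquad\text{so that}\quad\EE|\cC_p(o)|^2\le\chi(p)^3.
\end{equation}
By separating the pairs of vertices that lie in the same cluster, it also gives
\begin{equation}\label{varZ}
\EE[Z_p(k)^2]\le(\EE Z_p(k))^2+V\chi(p).
\end{equation}

\textbf{Markov property and Russo's formula.} Given $\cC_p(x)=S$, the weights of the edges not touching $S$ are independent and uniform on $[0,1]$. Those in $\partial S$ are independent of them and of each other, and uniform on $(p,1]$. The set of $q$-open edges is a Markov process in $q$, in which each closed edge opens at rate $1/(1-q)$. Hence, for any set function $F$,
\begin{equation}\label{russo}
\frac{d}{dq}\EE F(\cC_q(x))=\frac1{1-q}\,\EE\sum\nolimits_{(a,b)\in\partial\cC_q(x)}\big[F(\cC_q(x)\cup\cC_q(b))-F(\cC_q(x))\big].
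\end{equation}
For $q\ge p$, this remains true after conditioning on $\cC_p(x)$.

\begin{lemma}\label{lem_change}
Let $0\le q\le p<1$ with $p>0$.
\begin{enumerate}[(i)]
\item Suppose that $\mathsf E$ is increasing and that, whenever it occurs, it is implied by some set of at most $j$ open edges. Then $\PP_q(\mathsf E)\ge(q/p)^j\,\PP_p(\mathsf E)$.
\item Let $k\in[1,\infty]$. Examine the edges touching the known part of the cluster of $o$ one at a time, until at least $k$ vertices are found or no such edge remains. If $\mathsf E$ is determined by this exploration, then
\[
\Big(\sqrt{\PP_p(\mathsf E)}-\sqrt{\PP_q(\mathsf E)}\Big)^2\le\frac{\Delta(p-q)^2}{p(1-p)}\,\EE\big[|\cC_q(o)|\wedge k\big].
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), keep each $p$-open edge independently with probability $q/p$.

For (ii), the left side is at most the relative entropy of the law of the exploration under $\PP_q$ with respect to its law under $\PP_p$. By the chain rule, this entropy is the $\PP_q$-expected number of examined edges times the relative entropy of a single edge. The number of examined edges is at most $\Delta(|\cC_q(o)|\wedge k)$. The single-edge entropy is at most $(p-q)^2/(p(1-p))$.
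\end{proof}

\textbf{Universal tightness.} Let $M:=\min\{n\ge0:\PP(|\cC_p^{(1)}|\ge n)\le e^{-1}\}$. Hutchcroft \cite[Theorem 2.2]{Hut21} proved that on any finite graph and for all $t\ge1$,
\begin{equation}\label{tight}
\PP\big(|\cC_p^{(1)}|\ge tM\big)\le e^{-t/9}\qquad\text{and}\qquad\PP\big(|\cC_p^{(1)}|<M/t\big)\le27/t .
\end{equation}

\subsection{Consequences of the mean-field condition}

Estimates of the following kind are known (see \cite{B1,KN,Hut22}). We include proofs under \eqref{MF}.

\begin{lemma}\label{lem_basic}
Assume \eqref{MF}, and let $p=(1+\eps)p_c$ with $0\le\eps\le\eps_*$. Then:
\begin{enumerate}[(a)]
\item $\vartheta_p(k)\lesssim\eps+k^{-1/2}$ and $\EE[|\cC_p(o)|\wedge k]\lesssim\eps k+k^{1/2}$ for all $k\ge1$;
\item $f_p(\ell)\lesssim\eps+\ell^{-1}$ for all $\ell\ge1$;
\item $\chi(p)\lesssim\eps^2V+V^{1/3}$;
\item there is $c_1>0$ such that $\vartheta_{p_c}(k)\gtrsim k^{-1/2}$ for $1\le k\le c_1V^{2/3}$.
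\end{enumerate}
\end{lemma}

\begin{proof}
Note that $1-p\ge1/(2\Lambda)$. Let $\eps\le\eta\le1$ and $q=(1-\eta)p_c$. By Lemma \ref{lem_change}(ii) with $k=\infty$ and by \eqref{MF}, every event $\mathsf E$ determined by the edges touching the cluster of $o$ satisfies
\begin{equation}\label{entropy}
\PP_p(\mathsf E)\le2\PP_q(\mathsf E)+C\eta .
\end{equation}

(a) Take $\eta=\eps\vee k^{-1/2}$ in \eqref{entropy} and use $\vartheta_q(k)\le\Lambda/(\eta k)$. The second bound follows by summation.

(b) Suppose that an open self-avoiding path with $2\ell$ edges starts at $o$. Each of its first $\ell$ vertices is connected to $o$ and, disjointly, starts such a path with $\ell$ edges. The BK inequality gives $\ell f_q(2\ell)\le\chi(q)f_q(\ell)$. For $\ell\ge8\Lambda$, apply \eqref{entropy} with $\eps=0$ and $\eta=8\Lambda/\ell$ to get
\[
f_{p_c}(2\ell)\le\tfrac14f_{p_c}(\ell)+C/\ell .
\]
Induction along powers of two yields $f_{p_c}(\ell)\lesssim1/\ell$. For $\ell\le1/\eps$, Lemma \ref{lem_change}(i) gives $f_p(\ell)\le ef_{p_c}(\ell)$. For larger $\ell$, use that $f_p$ is non-increasing.

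(c) Let $\eta=\eps\vee\frac12V^{-1/3}$ and $\ell=\lceil1/\eta\rceil$. A self-avoiding path with more than $2\ell$ edges has two disjoint end pieces with $\ell$ edges each. By the BK inequality and Lemma \ref{lem_change}(i),
\[
\chi(p)\le Vf_p(\ell)^2+(p/q)^{2\ell}\chi(q)\lesssim V\eta^2+\eta^{-1}.
\]

(d) For $2\le n\le2\chi(p_c)^2$, choose $q\le p_c$ with $\chi(q)=\sqrt{n/2}$. Since $y\wedge n\ge y-y^2/n$ for $y\ge0$, \eqref{tree} gives
\[
\EE[|\cC_{p_c}(o)|\wedge n]\ge\chi(q)-\chi(q)^3/n=\sqrt{n/8}.
\]
By (a), the left side is at most $C\sqrt k+n\vartheta_{p_c}(k)$. Take $n$ to be a sufficiently large constant multiple of $k$.
\end{proof}

\subsection{The two-point function on the torus}\label{sec_torus_pre}

Assume \eqref{A}. On the torus, $|x-y|$ denotes the quotient sup-norm distance. We quote two results of Hutchcroft, Michta and Slade \cite[Theorem 1.1 and Corollary 1.4]{HMS}:
\begin{align}
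\tau_q^{\ZZ}(x)&\lesssim g(x)\,e^{-c\sqrt{p_c-q}\,|x|} &&\text{for }0<q\le p_c;\label{HMS1}\\
T(x,y)&\asymp g(x-y)+V^{-2/3} &&\text{on }\TT_r^d,\text{ for all large }r.\label{HMS2}
\end{align}
Since $\lambda$ in Theorem \ref{thm_torus} may be taken large, we always assume that $r$ is large.

\textbf{The lifted exploration.} Let $\pi:\ZZ^d\to\TT_r^d$ be the projection, and sample percolation with parameter $p$ on $\ZZ^d$. Start from $\cL=\{0\}$ and process the vertices of $\cL$ in their order of arrival. When processing $u$, go through its neighbors $v$ in a fixed order. If $\pi(v)\notin\pi(\cL)$, examine the edge $\{u,v\}$, and add $v$ to $\cL$ if that edge is open.

No two examined edges have the same projection. The projected procedure therefore has the law of the breadth-first search of $\cC_p(0)$ on the torus. The final set $\cL$ is spanned by a tree of open edges of $\ZZ^d$, and depth in this tree corresponds to intrinsic distance from $0$ on the torus. In particular, with $\vartheta^{\ZZ}_p$ and $\chi^{\ZZ}$ the quantities for $\ZZ^d$,
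\begin{equation}\label{dom}
\vartheta_p(k)\le\vartheta_p^{\ZZ}(k)\qquad\text{and}\qquad\chi(p)\le\chi^{\ZZ}(p).
\end{equation}

\begin{lemma}\label{lem_torus}
There is $\Lambda=\Lambda(d,L)$ such that $\TT_r^d$ and $p_c$ satisfy \eqref{MF} and all entries of $T^3$ are at most $\Lambda$. Moreover, every non-zero measure $\mu$ satisfies
\begin{equation}\label{maxp}
cV^{-2/3}|\mu|\le T\mu(y)\le C\max\nolimits_{a\in\operatorname{supp}\mu}T\mu(a)\qquad\text{for all }y\in\TT_r^d.
\end{equation}
\end{lemma}

\begin{proof}
Summing \eqref{HMS1} gives $\chi^{\ZZ}((1-\eta)p_c)\lesssim1/\eta$, and summing \eqref{HMS2} gives $\chi(p_c)\gtrsim V^{1/3}$. With \eqref{dom}, this proves \eqref{MF}.

Since $d>6$, the threefold convolution of $g$ on the torus is bounded, and $\sum_{x\in\TT_r^d}g(x)\lesssim r^2\le V^{1/3}$. Thus \eqref{HMS2} gives $T^3\lesssim1+V^{-2/3}(V^{1/3})^2\lesssim1$ entrywise.

The lower bound in \eqref{maxp} is immediate from \eqref{HMS2}. For the upper bound, let $a$ be a point of $\operatorname{supp}\mu$ nearest to $y$. Every $a'\in\operatorname{supp}\mu$ has $|a-a'|\le2|y-a'|$, so $T(y,a')\lesssim T(a,a')$.
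\end{proof}

\section{Linear growth of a critical cluster}\label{sec_growth}

In this section we prove Theorem \ref{thm_general}. Write $\chi_c:=\chi(p_c)$, and measure the strength of a set $S$ as an obstacle by
\[
\Psi(S):=\sum\nolimits_{x,y}\big[T(x,y)-\tau_{p_c}^S(x,y)\big].
\]
This quantity is non-decreasing in $S$. The next two lemmas hold on every finite transitive graph and for every choice of $p_c\in(0,1)$.

\begin{lemma}\label{lem_Psi}
For every vertex set $S$,
\begin{equation}\label{Psi_flux}
\Psi(S)\le\chi_c\Big(|S|+p_c\sum\nolimits_{(a,b)\in\partial S}\chi^S_{p_c}(b)\Big).
\end{equation}
Moreover,
\begin{equation}\label{Psi_mean}
\EE\,\Psi(\cC_{p_c}(o))=\EE|\cC_{p_c}(o)|^2 .
\end{equation}
\end{lemma}

\begin{proof}
The terms with $x\in S$ contribute $\chi_c|S|$ to $\Psi(S)$. Suppose that $x\notin S$ is connected to $y$, but not in $G\setminus S$. Cut an open self-avoiding path from $x$ to $y$ at its first entrance into $S$. The BK inequality gives
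\[
T(x,y)-\tau^S_{p_c}(x,y)\le\sum\nolimits_{(a,b)\in\partial S}\tau_{p_c}^S(x,b)\,p_c\,T(a,y).
\]
Summing over $x$ and $y$ proves \eqref{Psi_flux}.

By the Markov property, the average of $\tau_{p_c}^S(x,y)$ over $S=\cC_{p_c}(o)$ is the probability that $x$ and $y$ lie in a common $p_c$-cluster not containing $o$. Subtracting this from $T(x,y)$ leaves $\PP(x,y\in\cC_{p_c}(o))$. Summing over $x$ and $y$ proves \eqref{Psi_mean}.
\end{proof}

\begin{lemma}\label{lem_growth}
If $0<\eps\le1$ and $p=(1+\eps)p_c<1$, then
\[
\EE\big[\,|\cC_p(o)|\ \big|\ \cC_{p_c}(o)=\Gamma\,\big]\ge\frac{\eps\,\Psi(\Gamma)}{2\chi_c}.
\]
\end{lemma}

\begin{proof}
Work under the conditional law, and set $\phi(q):=\EE|\cC_q(o)|$ for $q\in[p_c,p]$. Given $\cC_q(o)=S$, the configuration on $G\setminus S$ is percolation with parameter $q\ge p_c$. The conditional mean of $|\cC_q(b)|$ for $b\notin S$ is thus at least $\chi^S_{p_c}(b)$. Since $S\supset\Gamma$, we have $\Psi(S)\ge\Psi(\Gamma)$. Hence \eqref{russo} and \eqref{Psi_flux} give
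\[
p_c\,\phi'(q)\ge\Psi(\Gamma)/\chi_c-\phi(q)\ge\Psi(\Gamma)/\chi_c-\phi(p).
\]
Integrating over $[p_c,p]$ yields $(1+\eps)\phi(p)\ge\eps\Psi(\Gamma)/\chi_c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_general}]
We may assume that $V$ is large, since otherwise the claims hold after adjusting the constants. By \eqref{MF} and Lemma \ref{lem_basic}(c), $\chi_c\asymp V^{1/3}$.

By \eqref{Psi_mean} and Lemma \ref{lem_basic}(d), $\EE\Psi(\cC_{p_c}(o))\gtrsim V$. On the other hand, \eqref{Psi_flux} and $p_c\Delta\le\Lambda$ give $\Psi(S)\lesssim\chi_c^2|S|$. Lemma \ref{lem_basic}(a) then shows that
\[
\EE\big[\Psi(\cC_{p_c}(o));\ |\cC_{p_c}(o)|<n\big]\lesssim V^{2/3}n^{1/2}.
\]
So if $n=cV^{2/3}$ with $c$ a sufficiently small constant, then
\[
\EE\big[\Psi(\cC_{p_c}(o));\ |\cC_{p_c}(o)|\ge n\big]\gtrsim V .
\]
Applying Lemma \ref{lem_growth} at every vertex, we obtain
\begin{equation}\label{mixed}
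\EE\big[|\cC_p^{(1)}|\,Z_{p_c}(n)\big]\ge\sum\nolimits_x\EE\big[|\cC_p(x)|;\ |\cC_{p_c}(x)|\ge n\big]\gtrsim V\cdot\frac{\eps V}{\chi_c}\asymp\eps V^{5/3}.
\end{equation}
By \eqref{varZ} and Lemma \ref{lem_basic}(a), $\EE[Z_{p_c}(n)^2]\lesssim V^{4/3}$. We combine the Cauchy--Schwarz inequality in \eqref{mixed} with Lemma \ref{lem_basic}(c) and $\eps\ge V^{-1/3}$:
\[
(\eps V)^2\lesssim\EE|\cC_p^{(1)}|^2\le\EE\sum\nolimits_i|\cC_p^{(i)}|^2=V\chi(p)\lesssim(\eps V)^2 .
\]
This proves $\chi(p)\asymp\eps^2V$. By \eqref{tight}, $\EE|\cC_p^{(1)}|\asymp M$ and $\EE|\cC_p^{(1)}|^2\asymp M^2$. Thus $M\asymp\eps V$, and the remaining claims follow from \eqref{tight}.
\end{proof}

\section{Joining two clusters}\label{sec_join}

This section contains the proof of Proposition \ref{prop_join}, whose notation we keep. Put $s:=\sigma p_c$.

Consider the auxiliary percolation in which the edges of $G\setminus K$ are open with probability $p_c$ and the edges of $\partial K$ are open with probability $s$. For $D$ disjoint from $K$ and $y\notin K\cup D$, let $h_D(y)$ be the probability that $y$ is connected to $K$ in $G\setminus D$ in this model. Equivalently,
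\begin{equation}\label{def_h}
h_D(y)=\EE\Big[1-(1-s)^{N(\cC_{p_c}^{K\cup D}(y),\,K)}\Big].
\end{equation}
The role of the harmonic average is played by
\[
Q:=\sum\nolimits_{y\in\Gamma}\mu(y)\,h_\emptyset(y).
\]

\subsection{The flux through a separating surface}

\begin{lemma}\label{lem_flux}
For every $D\supset\Gamma$ disjoint from $K$,
\[
Q\le s\,N(D,K)+p_c\sum\nolimits_{(a,b)\in\partial D:\,b\notin K}h_D(b).
\]
\end{lemma}

\begin{proof}
In the auxiliary model, take an open self-avoiding path from $y\in\Gamma$ to $K$, stopped when it first reaches $K$. Let $a$ be its last vertex in $D$ and $b$ the next vertex. The part before $a$ lies in $G\setminus K$. Either $b\in K$, or the rest of the path joins $b$ to $K$ in $G\setminus D$. By the BK inequality,
\[
h_\emptyset(y)\le\sum_{(a,b)\in\partial D:\,b\in K}T(y,a)\,s+\sum_{(a,b)\in\partial D:\,b\notin K}T(y,a)\,p_c\,h_D(b).
\]
Multiply by $\mu(y)$, sum over $y$, and use $T\mu\le1$.
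\end{proof}

\begin{lemma}\label{lem_Q}
We have $Q\gtrsim\min\{\sigma m,\ m^2|\nu|^{-3/2}\}$.
\end{lemma}

\begin{proof}
Consider ordinary critical percolation on all of $G$. For $y\in\Gamma$, set
\[
X:=\nu(\cC_{p_c}(y))\qquad\text{and}\qquad Y:=s\,N(\cC_{p_c}^K(y),K).
\]
Write $\mathbf E:=\sum_y\mu(y)\EE$, which is integration against a finite measure, and put $Q':=\mathbf E[Y\wedge1]$. Since $1-e^{-u}\ge\frac12(u\wedge1)$ for $u\ge0$, \eqref{def_h} gives $Q\ge Q'/2$.

We have $\mathbf EX=m$. By \eqref{tree}, $T\mu\le1$, and the Cauchy--Schwarz inequality for the positive semi-definite matrix $T$,
\begin{equation}\label{X2}
\begin{split}
\mathbf EX^2&\le\sum\nolimits_wT\mu(w)\,(T\nu(w))^2\le\langle\nu,T^2\nu\rangle\\
&\le\langle\nu,T\nu\rangle^{1/2}\langle\nu,T^3\nu\rangle^{1/2}\le\Lambda^{1/2}|\nu|^{3/2}.
\end{split}
\end{equation}

Next, condition on $\cC_{p_c}^K(y)=S$. This reveals nothing about the edges between $S$ and $K$, nor about the edges not touching $S$. An open path from $y$ to $u\in K$ leaves $S$ for the last time along an edge to some $a\in K$, and then joins $a$ to $u$ in $G\setminus S$. Since $T\nu\le1$,
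\begin{equation}\label{Xcond}
\EE\big[X\mid\cC_{p_c}^K(y)=S\big]\le p_c\,N(S,K)=Y/\sigma .
\end{equation}
We use \eqref{Xcond} on $\{Y\le1\}$, and the Cauchy--Schwarz inequality with \eqref{X2} on $\{Y>1\}$:
\[
m=\mathbf E[X;\,Y\le1]+\mathbf E[X;\,Y>1]\le Q'/\sigma+\big(\Lambda^{1/2}|\nu|^{3/2}Q'\big)^{1/2}.
\]
One of the two terms on the right is at least $m/2$, which proves the lemma.
\end{proof}

\subsection{Proof of Proposition \ref{prop_join}}

Condition on $\cC_{p_0}(x)=K$ and $\cC_{p_c}(z)=\Gamma$. Under this conditioning, the weights in $\partial K$ are uniform on $(p_0,1]$, and independent of each other and of the weights in $G\setminus K$. The latter have the law of uniform weights conditioned on $\cC_{p_c}^K(z)=\Gamma$. For $q\in[p_c,p_0]$, put
\[
D_q:=\cC_q^K(z),\qquad N_q:=N(D_q,K),\qquad F(q):=\EE\big[(1-s)^{N_q}\big].
\]
Each edge between $D_{p_0}$ and $K$ is $p$-open with probability $s/(1-p_0)\ge s$, and any such open edge connects $x$ to $z$. So the probability to be estimated is at most $F(p_0)$.

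By \eqref{russo} on the graph $G\setminus K$,
\[
-F'(q)\ge\EE\Big[(1-s)^{N_q}\sum\nolimits_{(a,b)\in\partial D_q:\,b\notin K}\Big(1-(1-s)^{N(\cC_q^K(b),\,K)}\Big)\Big].
\]
Given $D_q=D$, the configuration on $G\setminus(K\cup D)$ is percolation with parameter $q\ge p_c$. By \eqref{def_h}, the conditional mean of the summand is at least $h_D(b)$. Lemma \ref{lem_flux} therefore gives
\[
-p_cF'(q)\ge\EE\big[(1-s)^{N_q}(Q-sN_q)_+\big]\ge\tfrac Q2\,\EE\big[(1-s)^{N_q};\ sN_q\le\tfrac Q2\big]\ge\tfrac Q2\big(F(q)-e^{-Q/2}\big).
\]
Since $F(p_c)\le1$ and $p_0-p_c=\eps_0p_c$, it follows that
\[
F(p_0)\le e^{-Q/2}+e^{-\eps_0Q/2}\le2e^{-\eps_0Q/2}.
\]
Lemma \ref{lem_Q} completes the proof. \qed

\section{Absorption of large clusters}\label{sec_absorb}

From now on $G=\TT_r^d$, \eqref{A} holds, $0<\eps\le\eps_*$ and $p=(1+\eps)p_c$. By Lemma \ref{lem_torus}, both Lemma \ref{lem_basic} and Proposition \ref{prop_join} apply. The goal of this section is the following.

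\begin{proposition}\label{prop_mean}
For every $\delta>0$ there exist $A\ge1$ and $\lambda<\infty$ such that, whenever $\eps^3V\ge\lambda$,
\[
\EE|\cC_p^{(1)}|\ge\big(\vartheta_p(A\eps^{-2})-\delta\eps\big)V .
\]
\end{proposition}

We first construct the two measures required by Proposition \ref{prop_join}.

\subsection{Measures with bounded potential}

\begin{lemma}\label{lemma_pair}
For all vertices $x,y$ and all $n\ge1$,
\begin{align}
\PP\big(y\in\cC_{p_c}(x),\ |\cC_{p_c}(x)|\ge n\big)&\lesssim n^{-1/2}\,T^2(x,y),\label{pair1}\\
\PP\big(y\in\cC_p(x),\ |\cC_p(x)|\ge\eps^{-2}\big)&\lesssim\eps^2+\eps\,T^2(x,y).\label{pair2}
\end{align}
\end{lemma}

\begin{proof}
Mark each vertex independently with probability $1/n$. A set of at least $n$ vertices contains a mark with probability at least $1-e^{-1}$. It thus suffices to bound the probability that $x$ and $y$ lie in a common cluster that contains a mark. On this event, some vertex $w$ is joined by three edge-disjoint open self-avoiding paths to $x$, to $y$ and to a mark.

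At parameter $q$, a given vertex is connected to a mark with probability at most $n^{-1}\EE[|\cC_q(o)|\wedge n]$. For $q=p_c$ this is $O(n^{-1/2})$ by Lemma \ref{lem_basic}(a). The BK inequality and a sum over $w$ give \eqref{pair1}.

For \eqref{pair2}, take $n=\eps^{-2}$ and $\ell=\lceil1/\eps\rceil$. The probability of being connected to a mark is now $O(\eps)$. There are two cases.

\noindent\textbf{Case 1:} the path to $x$ or the path to $y$ has more than $\ell$ edges. Then one of $x,y$ starts an open self-avoiding path with $\ell$ edges, and disjointly the other is connected to a mark. By the BK inequality and Lemma \ref{lem_basic}(b), this has probability $O(\eps^2)$.

\noindent\textbf{Case 2:} both paths have at most $\ell$ edges. By the BK inequality and Lemma \ref{lem_change}(i), this has probability at most $C\eps\sum_w(1+\eps)^{2\ell}T(x,w)T(w,y)\lesssim\eps T^2(x,y)$.
\end{proof}

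\begin{lemma}\label{lem_seed}
For every $\alpha\in(0,c_1\wedge1)$ there is $\beta=\beta(\alpha)\in(0,1]$ with the following property. Call a set $\Gamma$ a \emph{seed} if $|\Gamma|\ge\alpha V^{2/3}$ and $\Gamma$ supports a measure $\mu$ with $\beta\le T\mu\le1$ everywhere. If $\alpha V^{2/3}\ge1$, then the event $\mathsf S$ that some $p_c$-cluster is a seed satisfies $\PP(\mathsf S)\ge1-C\alpha$.
\end{lemma}

\begin{proof}
Let $n=\alpha V^{2/3}$. By Chebyshev's inequality, \eqref{varZ} and Lemma \ref{lem_basic}(c,d),
\[
\PP\big(Z_{p_c}(n)=0\big)\le\frac{V\chi(p_c)}{V^2\vartheta_{p_c}(n)^2}\lesssim\alpha .
\]
By \eqref{pair1} and the bound on $T^3$, the random variable
\[
W:=\sum_{x:\,|\cC_{p_c}(x)|\ge n}\ \sum_{y\in\cC_{p_c}(x)}T(x,y)
\]
has mean $O(Vn^{-1/2})=O(\alpha^{-3/2}n)$. So, with probability at least $1-C\alpha$, there is a $p_c$-cluster $\Gamma$ with $|\Gamma|\ge n$, and $W\le\alpha^{-5/2}n$.

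On this event, the set $\Gamma':=\{a\in\Gamma:T\one_\Gamma(a)\le2\alpha^{-5/2}\}$ contains at least half of $\Gamma$. By \eqref{maxp}, the measure $\mu=c\,\alpha^{5/2}\one_{\Gamma'}$ satisfies $c'\alpha^{7/2}\le T\mu\le1$ everywhere.
\end{proof}

\begin{lemma}\label{lem_charged}
There is $c_2>0$ with the following property. Let $A\ge1$ be such that $k:=A\eps^{-2}\le V^{2/3}$. Call a set $K$ \emph{charged} if it supports a measure $\nu$ with $T\nu\le1$ everywhere and $|\nu|\ge c_2A^{11/20}\eps^{-2}$. Then for every $p_0\le p$,
\[
\PP\big(|\cC_{p_0}(o)|\ge k,\ \cC_{p_0}(o)\text{ is not charged}\big)\lesssim A^{-1/20}\eps .
\]
\end{lemma}

\begin{proof}
Let $R:=k^{1/(d-2)}$ and
\[
u(x):=\sum\nolimits_{y\in\cC_{p_0}(x):\,|x-y|\le R}g(x-y).
\]
Since $d\ge7$, we have $\eps R^2\le\eps k^{2/5}\le A^{2/5}$. By \eqref{pair2}, monotonicity in the parameter, and $g\lesssim T$,
\[
\EE\big[u(x);\ |\cC_{p_0}(x)|\ge k\big]\lesssim\eps^2R^2+\eps\,T^3(x,x)\lesssim A^{2/5}\eps .
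\]
Call $x$ \emph{crowded} if $u(x)>A^{9/20}$. By Markov's inequality, the expected number of crowded vertices in $p_0$-clusters of size at least $k$ is $O(A^{-1/20}\eps V)$. The same bound therefore holds for the expected total size of those clusters of size at least $k$ in which most vertices are crowded.

Any other $p_0$-cluster $K$ with $|K|\ge k$ contains a set $K'$ of exactly $\lceil k/2\rceil$ vertices that are not crowded. For $a\in K'$, \eqref{HMS2} gives
\[
T\one_{K'}(a)\lesssim u(a)+k\big(R^{2-d}+V^{-2/3}\big)\lesssim A^{9/20}.
\]
By \eqref{maxp}, the measure $\nu=cA^{-9/20}\one_{K'}$ shows that $K$ is charged. The lemma follows by transitivity.
\end{proof}

\subsection{Proof of Proposition \ref{prop_mean}}

We choose $\alpha$ small, then $A$ large, and finally $\lambda$ large. The last choice ensures that $k:=A\eps^{-2}\le V^{2/3}$ and $n:=\alpha V^{2/3}\ge1$. Set
\[
\sigma:=A^{-21/40}\eps,\qquad\eps_0:=\eps-\sigma\ge\eps/2,\qquad p_0:=(1+\eps_0)p_c .
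\]
By Lemma \ref{lem_basic}(a), $\vartheta_p(k)\lesssim\eps$ and $\EE[|\cC_{p_0}(o)|\wedge k]\lesssim\eps k$. Hence Lemma \ref{lem_change}(ii) gives
\begin{equation}\label{cont}
\vartheta_p(k)-\vartheta_{p_0}(k)\lesssim\sqrt\eps\cdot\sigma\sqrt{\eps k}=A^{-1/40}\eps .
\end{equation}

Let $W_1$ be the total size of the $p_0$-clusters that have at least $k$ vertices and are not charged. By Lemma \ref{lem_charged},
\begin{equation}\label{W1}
\EE W_1\lesssim A^{-1/20}\eps V .
\end{equation}

Call $(K,\Gamma)$ a \emph{pair} if $K$ is a charged $p_0$-cluster with $|K|\ge k$, $\Gamma$ is a $p_c$-cluster that is a seed, and $K\cap\Gamma=\emptyset$. These properties depend on the weights only through the vertex sets of the two clusters. For the corresponding measures, $m\ge\beta|\nu|$, and so
\[
\eps_0\min\big\{\sigma m,\ m^2|\nu|^{-3/2}\big\}\ge\tfrac12\beta^2\eps\min\big\{\sigma|\nu|,\ |\nu|^{1/2}\big\}\gtrsim\beta^2A^{1/40}.
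\]
Let $W_2$ be the sum of $|K|$ over all pairs for which $K$ and $\Gamma$ lie in different $p$-clusters. We count each pair through the vertices $x\in K$ and $z\in\Gamma$, using $|\Gamma|\ge n$. Proposition \ref{prop_join} gives
\[
\EE W_2\le2e^{-c\beta^2A^{1/40}}\,n^{-1}\sum\nolimits_{x,z}\PP\big(|\cC_{p_0}(x)|\ge k,\ z\notin\cC_{p_0}(x),\ |\cC_{p_c}(z)|\ge n\big).
\]
Conditioning on $\cC_{p_0}(x)$ shows that each summand is at most $\vartheta_{p_0}(k)\vartheta_{p_c}(n)\lesssim\eps n^{-1/2}$. Therefore
\begin{equation}\label{W2}
\EE W_2\lesssim\alpha^{-3/2}e^{-c\beta^2A^{1/40}}\eps V .
\end{equation}

On the event $\mathsf S$, fix a $p_c$-cluster $\Gamma$ that is a seed. Every $p_0$-cluster either contains $\Gamma$ or is disjoint from it. So the $p$-cluster containing $\Gamma$ contains every $p_0$-cluster of size at least $k$, apart from clusters counted in $W_1$ or $W_2$. Thus
\[
|\cC_p^{(1)}|\ge\one_{\mathsf S}\,Z_{p_0}(k)-W_1-W_2 .
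\]
A superset of a seed is a seed, so both $\one_{\mathsf S}$ and $Z_{p_0}(k)$ are non-increasing in the weights. By the Harris inequality and Lemma \ref{lem_seed},
\[
\EE[\one_{\mathsf S}Z_{p_0}(k)]\ge(1-C\alpha)\vartheta_{p_0}(k)V.
\]
Together with \eqref{cont}, \eqref{W1} and \eqref{W2}, this gives
\[
V^{-1}\EE|\cC_p^{(1)}|\ge\vartheta_p(k)-C\eps\Big(\alpha+A^{-1/40}+\alpha^{-3/2}e^{-c\beta^2A^{1/40}}\Big).
\]
Since $\beta$ depends only on $\alpha$, the error term is at most $\delta\eps$ for our order of choices. \qed

\section{Density of the giant cluster}\label{sec_lattice}

It remains to prove a matching bound on the second moment and to identify the density as $\theta(p)$. Both steps use the intrinsic radius. Let $\operatorname{rad}\cC_p^S(x)$ be the largest distance from $x$ in the graph of $p$-open edges on $\cC_p^S(x)$. For $B\ge1$, put
\[
\ell:=\lceil B/\eps\rceil,\qquad\rho:=\max\nolimits_{S,\,x\notin S}\PP\big(\operatorname{rad}\cC_p^S(x)\ge3\ell\big),\qquad q:=(1-\eps)p_c .
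\]
Note that $(p/q)^{\ell}\le C(B)$.

\subsection{Comparison with the full lattice}

\begin{lemma}\label{lem_rho}
For all $A,B\ge1$,
\begin{align}
\rho&\le\vartheta_p(A\eps^{-2})+CA\eps/B,\label{rho1}\\
\chi(p)&\le\rho^2V+C(B)/\eps,\label{rho2}\\
\theta(p)&\le\rho+C(B)\,\eps\,(\eps^3V)^{-1}.\label{rho3}
\end{align}
\end{lemma}

\begin{proof}
For \eqref{rho1}, let $k=A\eps^{-2}$, and suppose that $\cC_p^S(x)$ has radius at least $3\ell$ but fewer than $k$ vertices. Then some intrinsic sphere with radius in $[\ell,2\ell)$ has between $1$ and $k/\ell$ vertices. Explore the spheres in increasing order until the first such sphere is found. One is found with probability at most $f_p(\ell)$. One of its vertices must then start an open self-avoiding path with $\ell$ edges that avoids all earlier spheres, and these edges have not been examined. Thus $\rho\le\vartheta_p(k)+(k/\ell)f_p(\ell)^2$, and Lemma \ref{lem_basic}(b) gives \eqref{rho1}.

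For \eqref{rho2}, Lemma \ref{lem_change}(i) shows that the expected number of vertices within intrinsic distance $6\ell$ of $o$ is at most $(p/q)^{6\ell}\chi(q)\le C(B)/\eps$. Suppose now that $y\in\cC_p(o)$ is at a larger distance, and let $S$ be the intrinsic ball of radius $3\ell$ around $o$. Then $\operatorname{rad}\cC_p(o)\ge3\ell$, $y\notin S$ and $\operatorname{rad}\cC_p^S(y)\ge3\ell$. The set $S$ and the first of these events are determined by edges touching $S$. So the three events together have probability at most $\rho^2$.

For \eqref{rho3}, run the lifted exploration of Section \ref{sec_torus_pre}. Its tree has depth at least $3\ell$ with probability at most $\rho$. Suppose that the depth is smaller and that $0$ lies in an infinite cluster of $\ZZ^d$. An infinite open path from $0$ leaves the finite set $\cL$ for the last time along some $(u,v)\in\partial\cL$. This edge is open and $v\notin\cL$, so the edge was not examined. Hence $\pi(v)=\pi(v')$ for some $v'\in\cL$, and $v'\ne v$.

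The edges not touching $\cL$ have not been examined. So, given the exploration, a vertex $v\notin\cL$ is connected to infinity outside $\cL$ with probability at most $\theta(p)$. Therefore
\[
\theta(p)\le\rho+\theta(p)\,\EE H,
\]
where $H$ counts the triples $(u,v,v')$ such that $u,v'\in\cL$ have depth less than $3\ell$, $v$ is adjacent to $u$, and $v'-v\in r\ZZ^d\setminus\{0\}$.

The tree paths from $0$ to $u$ and to $v'$ form three edge-disjoint open paths with a common endpoint, each having at most $3\ell$ edges. By the BK inequality and Lemma \ref{lem_change}(i),
\[
\EE H\le C(B)\,\chi^{\ZZ}(q)\sum\nolimits_{\|e\|_1\le L}\ \sum\nolimits_{j\in\ZZ^d\setminus\{0\}}(\tau_q^{\ZZ}*\tau_q^{\ZZ})(e+rj).
\]
From \eqref{HMS1} we have $\chi^{\ZZ}(q)\lesssim1/\eps$ and $(\tau_q^{\ZZ}*\tau_q^{\ZZ})(x)\lesssim(1+|x|)^{4-d}e^{-c\sqrt\eps|x|}$. Also $|e+rj|\ge r|j|/2$. It follows that
\[
\EE H\le C(B)\,\eps^{-1}r^{4-d}\sum\nolimits_{i\ge1}i^3e^{-c\sqrt\eps\,ri}\le C(B)\,\eps^{-1}r^{4-d}(\sqrt\eps\,r)^{-4}=\frac{C(B)}{\eps^3V}.
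\]
Since $\theta(p)\lesssim\eps$, this proves \eqref{rho3}.
\end{proof}

\subsection{Proof of Theorem \ref{thm_torus}}

Fix $\delta\in(0,1)$, take $A$ and $\lambda$ from Proposition \ref{prop_mean}, and let $k=A\eps^{-2}$. We first claim that
\begin{equation}\label{upper_theta}
\vartheta_p(k)\le\theta(p)+\delta\eps .
\end{equation}
Keep $p$ fixed and consider tori of growing side length. For any $k'\ge1$, we have $|\cC_p^{(1)}|\le Z_p(k')+k'$. So, on every sufficiently large torus, Proposition \ref{prop_mean} and \eqref{dom} give
\[
\vartheta_p(k)-\delta\eps\le V^{-1}\EE|\cC_p^{(1)}|\le\vartheta_p^{\ZZ}(k')+k'/V .
\]
The event defining $\vartheta_p(k)$ is local, so $\vartheta_p(k)=\vartheta_p^{\ZZ}(k)$ once the side length is large. Letting the side length and then $k'$ tend to infinity, we obtain $\vartheta_p^{\ZZ}(k)\le\theta(p)+\delta\eps$. By \eqref{dom}, \eqref{upper_theta} now holds on every torus.

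Choose $B$ so large that $CA/B\le\delta$ in \eqref{rho1}. Then increase $\lambda$ so that $C(B)/\lambda\le\delta$ in \eqref{rho2} and \eqref{rho3}. For $\eps^3V\ge\lambda$, \eqref{rho1} and \eqref{rho3} give $\vartheta_p(k)\ge\theta(p)-2\delta\eps$. Proposition \ref{prop_mean} thus yields
\begin{equation}\label{first}
\EE|\cC_p^{(1)}|\ge(\theta(p)-3\delta\eps)V .
\end{equation}
Similarly, \eqref{rho1}, \eqref{rho2} and \eqref{upper_theta} yield
\begin{equation}\label{second}
\EE\sum\nolimits_i|\cC_p^{(i)}|^2=V\chi(p)\le\big[(\theta(p)+2\delta\eps)^2+\delta\eps^2\big]V^2 .
\end{equation}
By \eqref{first}, \eqref{second} and $\theta(p)\lesssim\eps$, the left side of \eqref{main} equals
\[
V\chi(p)-2\theta(p)V\,\EE|\cC_p^{(1)}|+\theta(p)^2V^2\le\big[10\,\delta\eps\,\theta(p)+5\,\delta\eps^2\big]V^2\lesssim\delta(\eps V)^2 .
\]
Since $\delta$ is arbitrary, this proves \eqref{main}. The three limits in the theorem follow from \eqref{main}, $\theta(p)\asymp\eps$ and $V\chi(p)=\EE\sum_i|\cC_p^{(i)}|^2$. \qed

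\begin{thebibliography}{99}

\bibitem{AN} M. Aizenman and C. M. Newman. Tree graph inequalities and critical behavior in percolation models. \emph{J. Stat. Phys.} 36, 1984.

\bibitem{AKS} M. Ajtai, J. Koml\'os and E. Szemer\'edi. Largest random component of a $k$-cube. \emph{Combinatorica} 2, 1982.

\bibitem{AS} A. Asselah and B. Schapira. On the number of pioneers in high-dimensional critical percolation. arXiv:2610.35553, 2026.

\bibitem{ASS} A. Asselah, B. Schapira and P. Sousi. Capacity in high dimensional percolation. Preprint, 2025.

\bibitem{BA} D. J. Barsky and M. Aizenman. Percolation critical exponents under the triangle condition. \emph{Ann. Probab.} 19, 1991.

\bibitem{BS} I. Benjamini and O. Schramm. Percolation beyond $\ZZ^d$, many questions and a few answers. \emph{Electron. Commun. Probab.} 1, 1996.

\bibitem{BN} A. Blanc-Renaudie and A. Nachmias. Critical percolation on the discrete torus in high dimensions. Preprint, 2025.

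\bibitem{Bol} B. Bollob\'as. The evolution of random graphs. \emph{Trans. Amer. Math. Soc.} 286, 1984.

\bibitem{B1} C. Borgs, J. T. Chayes, R. van der Hofstad, G. Slade and J. Spencer. Random subgraphs of finite graphs I. The scaling window under the triangle condition. \emph{Random Structures Algorithms} 27, 2005.

\bibitem{B2} C. Borgs, J. T. Chayes, R. van der Hofstad, G. Slade and J. Spencer. Random subgraphs of finite graphs II. The lace expansion and the triangle condition. \emph{Ann. Probab.} 33, 2005.

\bibitem{B3} C. Borgs, J. T. Chayes, R. van der Hofstad, G. Slade and J. Spencer. Random subgraphs of finite graphs III. The phase transition for the $n$-cube. \emph{Combinatorica} 26, 2006.

\bibitem{CD} Z. Cai and J. Ding. Quasi-multiplicativity and regularity for metric graph Gaussian free fields. arXiv:2412.05706, 2024.

\bibitem{DM} V. Dewan and S. Muirhead. Upper bounds on the one-arm exponent for dependent percolation models. \emph{Probab. Theory Related Fields} 185, 2023.

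\bibitem{DERST} S. Diskin, P. Easo, R. Ramanan Radhakrishnan, B. Sudakov and V. Tassion. Supercritical sharpness of percolation. arXiv:2603.03257, 2026.

\bibitem{DT} H. Duminil-Copin and V. Tassion. A new proof of the sharpness of the phase transition for Bernoulli percolation and the Ising model. \emph{Comm. Math. Phys.} 343, 2016.

\bibitem{EH} P. Easo and T. Hutchcroft. Supercritical percolation on finite transitive graphs I: Uniqueness of the giant component. \emph{Duke Math. J.} 173, 2024.

\bibitem{FH} R. Fitzner and R. van der Hofstad. Mean-field behavior for nearest-neighbor percolation in $d>10$. \emph{Electron. J. Probab.} 22, 2017.

\bibitem{Gri} G. Grimmett. \emph{Percolation}, second edition. Springer, 1999.

\bibitem{GHL} C. Gu, T. Hutchcroft and X. Li. Diffusivity and metric exponents for slightly supercritical percolation in high dimensions. arXiv:2611.30115, 2026.

\bibitem{Hara} T. Hara. Decay of correlations in nearest-neighbor self-avoiding walk, percolation, lattice trees and animals. \emph{Ann. Probab.} 36, 2008.

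\bibitem{HHS} T. Hara, R. van der Hofstad and G. Slade. Critical two-point functions and the lace expansion for spread-out high-dimensional percolation and related models. \emph{Ann. Probab.} 31, 2003.

\bibitem{HH1} M. Heydenreich and R. van der Hofstad. Random graph asymptotics on high-dimensional tori. \emph{Comm. Math. Phys.} 270, 2007.

\bibitem{HH2} M. Heydenreich and R. van der Hofstad. Random graph asymptotics on high-dimensional tori II: volume, diameter and mixing time. \emph{Probab. Theory Related Fields} 149, 2011.

\bibitem{HHbook} M. Heydenreich and R. van der Hofstad. \emph{Progress in High-Dimensional Percolation and Random Graphs}. Springer, 2017.

\bibitem{HL} R. van der Hofstad and M. J. Luczak. Random subgraphs of the 2D Hamming graph: the supercritical phase. \emph{Probab. Theory Related Fields} 147, 2010.

\bibitem{HN} R. van der Hofstad and A. Nachmias. Hypercube percolation. \emph{J. Eur. Math. Soc.} 19, 2017.

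\bibitem{Hut21} T. Hutchcroft. Power-law bounds for critical long-range percolation below the upper-critical dimension. \emph{Probab. Theory Related Fields} 181, 2021.

\bibitem{Hut22} T. Hutchcroft. On the derivation of mean-field percolation critical exponents from the triangle condition. \emph{J. Stat. Phys.} 189, 2022.

\bibitem{HMS} T. Hutchcroft, E. Michta and G. Slade. High-dimensional near-critical percolation and the torus plateau. \emph{Ann. Probab.} 51, 2023. arXiv:2107.12971.

\bibitem{KN} G. Kozma and A. Nachmias. The Alexander--Orbach conjecture holds in high dimensions. \emph{Invent. Math.} 178, 2009.

\bibitem{Lieb} E. H. Lieb. A refinement of Simon's correlation inequality. \emph{Comm. Math. Phys.} 77, 1980.

\bibitem{Luc} T. \L uczak. Component behavior near the critical point of the random graph process. \emph{Random Structures Algorithms} 1, 1990.

\bibitem{LW} T. Lupu and W. Werner. The random pseudo-metric on a graph defined via the zero-set of the Gaussian free field on its metric graph. \emph{Probab. Theory Related Fields} 171, 2018.

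\bibitem{PS} R. Panis and B. Schapira. On reversing the Simon--Lieb inequality in high-dimensional percolation. arXiv:2605.30299, 2026.

\bibitem{Sim} B. Simon. Correlation inequalities and the decay of correlations in ferromagnets. \emph{Comm. Math. Phys.} 77, 1980.

\end{thebibliography}

\end{document}
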